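\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\es}{\varnothing}

\begin{document}

\title[Semi-free $S^1$-actions with isolated fixed points]{Rigidity and exotic examples for semi-free $S^1$-actions with isolated fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gonz\'alez proved that a closed symplectic $2n$-manifold with a semi-free circle action and a finite non-empty fixed set has the small quantum cohomology of $(\bb{P}^1)^n$. He later asked whether it is equivariantly symplectomorphic to this product. We prove that it is, in every dimension, when the action preserves a K\"ahler structure. In general the Gromov--Witten classes agree with those of the product in all genera. Nevertheless, for every $n\ge4$ and generic symplectic areas, we construct examples that are not even homotopy equivalent to the product.
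\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $S^1=\bb{R}/\bb{Z}$ act symplectically on a compact connected symplectic manifold $(M,\om)$ of dimension $2n$. The action is \emph{semi-free} if each stabilizer is either trivial or the whole circle. When it is semi-free and its fixed set is finite and non-empty, we call $M$ an \emph{HTW manifold}, borrowing the initials used in \cite{ACG}. The model is $Y^n=(\bb{P}^1)^n$ with the diagonal rotation and the product form $\om_\la$ whose factors have areas $\la_1,\dots,\la_n$.

Hattori \cite{Ha} and Tolman--Weitsman \cite{TW} showed that an HTW manifold has the cohomology ring $\bb{Z}[x_1,\dots,x_n]/(x_i^2)$, the Chern classes and the equivariant cohomology of $Y^n$. The coefficients in $[\om]=\sum\la_ix_i$ are positive, and we call them the \emph{areas} of $M$. Gonz\'alez \cite{G1} proved that the small quantum cohomology of $M$ is also that of $Y^n$. In \cite{G2} he asked whether $M$ is equivariantly symplectomorphic to $(Y^n,\om_\la)$. This holds for $n=2$ by Karshon \cite{Ka} and for $n=3$ by \cite{G2}; see \cite{KW} for corrections to the gluing argument of \cite{G2}. Gonz\'alez and Uribe \cite{GU} expected it to hold in all dimensions.

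In higher dimensions, results beyond cohomology have needed further hypotheses. If $M$ is toric it is diffeomorphic to $Y^n$, by Il'inskii and Masuda--Panov \cite{MP}. Recently \'Alvarez, Clarke and Gonz\'alez \cite{ACG} proved that a projective HTW manifold is biholomorphic to $Y^n$ if the classes $x_i$ are nef. They also observed that the Hirzebruch surface $\bb{F}_2$ is a projective example where nefness fails. Our main theorem extends the result of \cite{G1} and answers the question in both the K\"ahler and the symplectic settings.

\begin{thm}\label{main}
Let $0<\la_1\le\dots\le\la_n$.
\begin{itemize}
\item[a)] Let $M$ be an HTW manifold with areas $\la$. Matching the generators $x_i$ identifies the Gromov--Witten classes of $M$ with those of $(Y^n,\om_\la)$, for every genus, homology class and number of marked points.
\item[b)] If moreover the action preserves an $\om$-compatible integrable complex structure, then $M$ is equivariantly symplectomorphic to $(Y^n,\om_\la)$.
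\item[c)] Suppose that $n\ge4$ and $\la_r<\la_{n-2}$ for some $r\ge1$. Then there are HTW manifolds $M_1,\dots,M_r$ with areas $\la$ such that no two of $Y^n,M_1,\dots,M_r$ are homotopy equivalent. The action on $M_1$ extends to an effective Hamiltonian action of a torus of rank $n-1$.
\end{itemize}
\end{thm}

The rank $n-1$ cannot be raised, in view of the toric case. The bound on $n$ cannot be lowered either, so we obtain the exact range of dimensions.

\begin{cor}\label{range}
All HTW manifolds of dimension $2n$ are equivariantly symplectomorphic to products if and only if $n\le3$. For $n\ge4$ and any distinct areas, there are HTW manifolds of at least $n-2$ homotopy types, all with the same Gromov--Witten classes.
\end{cor}

The proof of b) also describes the projective examples, with no nefness assumption.

\begin{cor}\label{proj}
Let $X$ be a smooth connected projective variety of dimension $n$ with a $\bb{C}^*$-action whose fixed set is finite and whose tangent weights are $\pm1$. Then $X$ is $S^1$-equivariantly diffeomorphic to $Y^n$. Its complex structure is a $C^\infty$ limit of invariant complex structures, each equivariantly biholomorphic to $Y^n$.
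\end{cor}

One case is not settled here. When $n\ge4$ and $\la_1=\la_{n-2}$, which includes the monotone case, we do not know whether $M$ must be standard without the K\"ahler hypothesis.

Part a) is a formal consequence of \cite{G1} and Teleman's reconstruction theorem, so the substance of the paper lies in b) and c). For b) we show that the complex structure has enough invariant deformations to put the gradient spheres below the points of index two in general position. This forces the deformed manifold to be a product. The cohomology estimate behind it is of the kind used by Wu \cite{Wu} and Teleman \cite{Te1}.

For c) we projectivize an equivariant rank two bundle over $(\bb{P}^1)^3$ which has no Chern classes but has a non-zero Atiyah--Rees invariant \cite{AR}. The idea of twisting a torus action by this element of $\pi_5(SU(2))$ is due to Goertsches, Konstantis and Zoller \cite{GKZ}. They used it over $S^6$ and $\bb{P}^3$ to show that a GKM graph does not determine the homotopy type. We observe that over $(\bb{P}^1)^3$ it is compatible with a semi-free circle, and we build a connection that realizes all the areas in c).

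In \S\ref{s:coh} we recall the cohomological results that we use. The deformation theory needed for b) is in \S\ref{s:def}, and the bundle needed for c) is in \S\ref{s:bundle}. Theorem \ref{main} and its corollaries are proved in \S\ref{s:proof}.

\section{Equivariant Cohomology and Quantum Cohomology}\label{s:coh}

This section fixes notation and states the earlier theorems on which we rely.

\subsection{Equivariant Cohomology}
Put $\cS=\{1,\dots,n\}$, and let $y\in H^2(BS^1;\bb{Z})$ be the Chern class of the representation of weight one.

\begin{thm}[\cite{Ha,TW}]\label{t:htw}
The action on an HTW manifold $M$ is Hamiltonian. Its fixed points can be labelled $p_I$, $I\subset\cS$, so that $p_I$ has $|I|$ weights $-1$ and $n-|I|$ weights $+1$. There are classes $a_i\in H^2_{S^1}(M;\bb{Z})$ with $a_i|_{p_I}=-y$ for $i\in I$ and $a_i|_{p_I}=0$ for $i\notin I$. Their images $x_i\in H^2(M;\bb{Z})$ satisfy
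$$
H^*(M;\bb{Z})=\bb{Z}[x_1,\dots,x_n]/(x_i^2),\quad \int_Mx_1\cdots x_n=1,\quad c(M)=\prod_i(1+2x_i).
$$
\end{thm}

We abbreviate $\{i\}$ to $i$ in subscripts. Let $\xi$ generate the action, and define $H$ by $\iota_\xi\om=-dH$ and $H(p_\es)=0$. Then $p_\es$ is the unique minimum of $H$. Restricting the equivariant extension of $[\om]=\sum\la_ix_i$ to $p_I$ gives $H(p_I)=\sum_{i\in I}\la_i$. In particular $\la_i>0$.

\begin{rmk}\label{r:sq}
Since $(\sum c_ix_i)^2=2\sum_{i<j}c_ic_jx_ix_j$, the primitive classes of square zero in $H^2(M;\bb{Z})$ are exactly the $\pm x_i$. Thus the areas are the absolute values of the coefficients of $[\om]$ in any integral basis of square-zero classes.
\end{rmk}

\subsection{Gromov--Witten Classes}
For $2g-2+k>0$ and $A\in H_2(M;\bb{Z})$, denote the Gromov--Witten classes by
$$
\mathrm{I}^M_{g,k,A}:H^*(M;\bb{Q})^{\otimes k}\longrightarrow H^*(\overline{\mathcal M}_{g,k};\bb{Q}).
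$$
They satisfy the Kontsevich--Manin axioms \cite{KM,FO}. For fixed $g$, $k$ and $c$, only finitely many $A$ with $\om(A)\le c$ give a non-zero class. Let $A_1,\dots,A_n$ be the basis of $H_2(M;\bb{Z})$ dual to $x_1,\dots,x_n$.

\begin{thm}[\cite{G1}]\label{t:gonz}
In the small quantum cohomology of an HTW manifold, $x_i*x_i=e^{A_i}$, and $x_{i_1}*\dots*x_{i_k}=x_{i_1}\cdots x_{i_k}$ for distinct indices.
\end{thm}

\begin{thm}[{\cite{Te2}; see also \cite[\S3]{PPZ}}]\label{t:tel}
A homogeneous cohomological field theory over $\bb{C}$ with flat unit and semisimple Frobenius algebra is determined by that Frobenius algebra, the grading operator, and the value of the Euler vector field at the origin.
\end{thm}

\section{Morse Cells and Deformations of the Complex Structure}\label{s:def}

Let $M$ be an HTW manifold. Denote by $\cJ$ the set of invariant integrable complex structures on $M$ that are tamed by $\om$ and admit some K\"ahler metric. We give $\cJ$ the $C^\infty$ topology. In this section we fix $J\in\cJ$ and put $X=(M,J)$. We first bound the weights on sheaf cohomology, and then use the bounds to move gradient spheres.

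\subsection{Morse Cells and Weights}
Because $\om$ tames $J$, the weights and Chern classes of $X$ are those of Theorem \ref{t:htw}. The circle action extends to a holomorphic action of $\bb{C}^*$. As $dH(-J\xi)=\om(\xi,J\xi)$, the function $H$ increases strictly along the non-constant orbits of $\bb{R}_{>0}\subset\bb{C}^*$.

A compact K\"ahler manifold with a holomorphic vector field whose zero set is finite and non-empty has $H^q(X,\cO)=0$ for $q>0$ \cite{CL}. Hence $X$ is projective, $\mathrm{Pic}(X)=H^2(M;\bb{Z})$, and the action is algebraic and lifts to every line bundle. Let $L_i$ be the line bundle with class $x_i$, linearized with weight $0$ at $p_\es$. Its equivariant Chern class is $a_i$, so its weight at $p_I$ is $-1$ if $i\in I$ and $0$ otherwise.

Write $T_{p_I}X=E_I^+\oplus E_I^-$ for the splitting into weights $+1$ and $-1$. By \cite{BB} the cells
$$
W_I^+=\{x:\lim_{s\to0}s\cdot x=p_I\},\qquad W_I^-=\{x:\lim_{s\to\infty}s\cdot x=p_I\}
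$$
are locally closed subvarieties, equivariantly isomorphic to $E_I^+$ and $E_I^-$. We list the fixed points, once and for all, so that $H$ is non-decreasing. The closure of $W_I^+$ meets another cell $W_K^+$ only if $H(p_K)>H(p_I)$. So the union $U_I$ of $W_I^+$ and all earlier cells is Zariski open, and $W_I^+$ is closed in $U_I$. The same holds for the cells $W_I^-$ in the reverse order. Sheaf cohomology below is algebraic.

\begin{lemma}\label{l:weights}
Let $\cF$ be an equivariant vector bundle on $X$ whose weights at all fixed points lie in $[a,b]$. Then the local cohomology $H^q_{W_I^+}(U_I,\cF)$ vanishes for $q\ne|I|$, and for $q=|I|$ its weights are at most $b-q$. The weights of $H^q(X,\cF)$ lie in $[a+q,b-q]$.
\end{lemma}

\begin{proof}
The cell $W=W_I^+$ is smooth of codimension $c=|I|$. Let $N$ be its normal bundle. The local cohomology sheaves of $\cF$ along $W$ vanish except in degree $c$. In that degree, the order of pole gives an exhaustive equivariant filtration with quotients
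$$
\cF|_W\otimes\det N\otimes\mathrm{Sym}^lN,\qquad l\ge0.
$$
These bundles have no higher cohomology, since $W$ is affine. Their weights at $p_I$ are at most $b-c$, because $N_{p_I}=E_I^-$. A non-zero weight vector in the space of sections has the weight of its leading Taylor term at $p_I$, and linear functions on $E_I^+$ have weight $-1$. So this weight is at most $b-c$, which proves the first claim.

The exact sequences of local cohomology now show, by induction along the list, that the weights of $H^q(U_I,\cF)$ are at most $b-q$. The last $U_I$ is $X$. The same argument with the cells $W_I^-$ gives the lower bound.
\end{proof}

\begin{cor}\label{c:coh}
The following hold.
\begin{itemize}
\item[a)] $H^2(X,TX)=0$, and the action on $H^1(X,TX)$ is trivial.
\item[b)] Every invariant class in $H^1(U_I,TX)$ extends to $X$.
\item[c)] $H^0(X,L_i)$ has a basis $\alpha_i,\beta_i$ of weights $0,-1$, and $\alpha_i(p_\es)\ne0$.
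\end{itemize}
\end{cor}

\begin{proof}
For $TX$ we can take $[a,b]=[-1,1]$, which gives a). The obstruction to extending a class in $H^1$ over the next cell $W_K^+$ lies in $H^2_{W_K^+}(U_K,TX)$. This group has only negative weights, which gives b).

For $L_i$ we can take $[a,b]=[-1,0]$. So $L_i$ has no higher cohomology, and the weights of its sections are $0$ and $-1$. The Todd class of $X$ is $\prod_j(1+x_j)$, hence
$$
\dim H^0(X,L_i)=\int_M(1+x_i)\prod_j(1+x_j)=2 .
$$
By considering leading Taylor terms, a non-zero section of weight $0$ cannot vanish at $p_\es$, and one of weight $-1$ cannot vanish at $p_\cS$. So each weight space has dimension at most one, and c) follows.
\end{proof}

\subsection{Invariant Deformations}
By an \emph{invariant family} through $J$ we mean an $S^1$-invariant complex structure on $\cX=M\times\Delta$, where $\Delta\subset\bb{C}$ is a disc around $0$, with the following properties. The projection $t:\cX\to\Delta$ is holomorphic, the structures $J_t$ on its fibres lie in $\cJ$, and $J_0=J$. We shrink $\Delta$ whenever necessary. The Kodaira--Spencer class of the family is the class in $H^1(X,TX)$ of the extension
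\begin{equation}\label{e:ext}
0\longrightarrow TX\longrightarrow T\cX|_X\stackrel{dt}{\longrightarrow}\cO_X\longrightarrow0 .
\end{equation}

\begin{lemma}\label{l:family}
Every $\kappa\in H^1(X,TX)$ is the Kodaira--Spencer class of an invariant family.
\end{lemma}

\begin{proof}
Choose an invariant Hermitian metric, with Green operator $G$. The harmonic representative $\varphi_1$ of $\kappa$ is invariant by Corollary \ref{c:coh} a). Since $H^2(X,TX)=0$, the unique power series with $\varphi(0)=0$ and
$$
\varphi(t)=t\varphi_1+\tfrac12\bar\partial^*G[\varphi(t),\varphi(t)]
$$
converges for small $t$ and defines a holomorphic family with class $\kappa$ \cite{KNS}. By uniqueness $\varphi(t)$ is invariant. For small $t$ the structure $J_t$ is tamed by $\om$, and it admits a K\"ahler metric by \cite{KS}.
\end{proof}

The group $\bb{C}^*$ acts on $\cX$, preserving the fibres. Near $(p_I,0)$, Bochner's linearization theorem gives holomorphic coordinates $(w^+,w^-,t)\in E_I^+\times E_I^-\times\Delta$ in which the action is $s\cdot(w^+,w^-,t)=(sw^+,s^{-1}w^-,t)$. We call this a \emph{linear chart}.

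\subsection{Deformations and Gradient Spheres}
For $j\in\cS$ the cell $W_j^-$ is a line. Its closure is the image of a holomorphic map
$$
u_j:\bb{P}^1\to X,\qquad u_j(sz)=s\cdot u_j(z),\qquad u_j(\infty)=p_j .
$$
The other end $e_j(J):=u_j(0)$ is a fixed point with $H(e_j(J))<H(p_j)$. In $Y^n$ it is always the minimum $p_\es$, but in $\bb{F}_2$, for example, it need not be.

\begin{lemma}\label{l:semi}
In an invariant family, for each small $t$, either $e_j(J_t)=e_j(J)$ or $H(e_j(J_t))<H(e_j(J))$. If the first alternative holds for all small $t$, then $u_j$ extends to an equivariant holomorphic map $u_j:\bb{P}^1\times\Delta\to\cX$ over $\Delta$.
\end{lemma}

\begin{proof}
Scale a linear chart at $p_j$ so that $u_j(z)=(0,1/z,0)$ for large $z$. Put $u_j(z,t)=(0,1/z,t)$, and extend this map to $(\bb{P}^1\setminus\{0\})\times\Delta$ by equivariance. Choose $z_0\neq0$ so that $u_j(z,0)$ lies in a linear chart at $e=e_j(J)$ for $|z|\le|z_0|$. In that chart write $u_j(z_0,t)=(w^+(t),w^-(t),t)$. Then $w^-(0)=0$.

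If $w^-(t)=0$, then $u_j(z,t)=((z/z_0)w^+(t),0,t)$ for $|z|\le|z_0|$. So $e_j(J_t)=e$, and this formula gives the extension over $z=0$. If $w^-(t)\ne0$ and $t$ is small, then as $z$ decreases the orbit passes close to a fixed sphere $\{w^+=0,\ |w^-|=\delta,\ t=0\}$. On this sphere $H<H(e)$, so $H(e_j(J_t))<H(e)$.
\end{proof}

Let $\Gamma_j$ be the space of invariant holomorphic sections of $u_j^*TX$ over $\bb{C}=\bb{P}^1\setminus\{\infty\}$, and write $e_j(J)=p_I$. An invariant section over $\bb{C}^*$ is determined by its value at one point. In a linear chart at either end it has the form $zb^++z^{-1}b^-$, where $b^\pm$ has weight $\pm1$. Looking at the end $z=0$, we get an isomorphism
\begin{equation}\label{e:gamma}
\Gamma_j\cong E_I^+,\qquad\tau\mapsto\tau'(0).
\end{equation}
Looking at the end $z=\infty$, we get a linear map that records the pole of a section:
$$
R_j:\Gamma_j\to E_j^+,\qquad R_j(\tau)=\lim_{z\to\infty}\tau(z)/z .
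$$
Its kernel contains the non-zero section $zu_j'(z)$. The next lemma will let us prescribe this pole. Note that $u_j(\bb{C})\subset W_I^+\subset U_j\setminus W_j^+$.

\begin{lemma}\label{l:key}
For every $j\in\cS$ and $b\in E_j^+$ there are an invariant family $\cX$ through $J$ and an invariant holomorphic section $\zeta$ of $T\cX|_X$ over $U_j\setminus W_j^+$ such that
$$
dt(\zeta)=1,\qquad\lim_{z\to\infty}\zeta(u_j(z))/z=-b .
$$
\end{lemma}

\begin{proof}
The cell $W=W_j^+$ is a smooth divisor in $U_j$. The fibre of $TX(W)|_W$ at $p_j$ is $T_{p_j}X\otimes E_j^-$. In a linear chart scaled as in the previous proof, $b/w^-$ is a vector of weight zero in this fibre. As $W$ is affine, it extends to a section $\rho$ of $TX(W)|_W$, which we can average to make invariant. The sequence
$$
0\longrightarrow TX\longrightarrow TX(W)\longrightarrow TX(W)|_W\longrightarrow0
$$
on $U_j$ gives an invariant class $\partial\rho\in H^1(U_j,TX)$. By Corollary \ref{c:coh} b) it is the restriction of some $\kappa\in H^1(X,TX)$. Let $\cX$ be an invariant family with class $\kappa$. The extension \eqref{e:ext} is algebraic, because $X$ is projective.

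On an affine cover of $U_j$, choose sections $\zeta_\nu$ of $T\cX|_X$ with $dt(\zeta_\nu)=1$, and sections $\rho_\nu$ of $TX(W)$ lifting $\rho$. The cocycles $\zeta_\nu-\zeta_{\nu'}$ and $\rho_\nu-\rho_{\nu'}$ represent the same class. After adding sections of $TX$ to the $\zeta_\nu$, we may assume that they are equal. Then the $\zeta_\nu-\rho_\nu$ glue to a section $\zeta$ with $dt(\zeta)=1$ and a pole of order at most one along $W$, with polar part $-\rho$. Averaging over the circle preserves these properties. Since $w^-=1/z$ along $u_j$, the limit is $-b$.
\end{proof}

\section{An Equivariant Bundle and its Coupling Form}\label{s:bundle}

We now construct a rank two bundle with connection over $B=(\bb{P}^1)^3$. We then show that it is non-trivial and that its projectivization is symplectic.

\subsection{The Bundle}\label{ss:bundle}
Let $\om_B$ be the product form with areas $\ell_1,\ell_2,\ell_3$, and fix $0<\mu<\min_k\ell_k$. The torus $T^3=(\bb{R}/\bb{Z})^3$ acts on $B$ with moment map $m:B\to Q=\prod_k[0,\ell_k]$. The preimage of the interior $Q^\circ$ is $B^\circ=Q^\circ\times T^3$, and there $\om_B=\sum dm_k\wedge d\theta_k$. Put
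$$
\Theta=\theta_1+\theta_2+\theta_3,\qquad\chi(t)=e^{2\pi i(t_1+t_2+t_3)},\qquad T^2=\ker\chi .
$$

Choose $\ell$ with $\mu<\ell<\min_k\ell_k$. Then $Q^\circ$ contains a segment which is a translate of $[0,\ell]\cdot(1,1,1)$. So there are affine coordinates $(s,\eta)\in\bb{R}\times\bb{R}^2$ with $\partial_s=(1,1,1)$, and a closed disc $D\subset\bb{R}^2$, such that $Z=[0,\ell]\times D$ lies in $Q^\circ$. Since $\ell>\mu$, there is a smooth function $\phi(s)$ which is $0$ for $s\le0$, is $1$ for $s\ge\ell$, and satisfies $0<\phi'<1/\mu$ on $(0,\ell)$.

The rank one orthogonal projections of $\bb{C}^2$ form a two-sphere, containing $P_0=\mathrm{diag}(1,0)$ and $P_1=\mathrm{diag}(0,1)$. Choose a smooth map $P(\eta)$ from $\bb{R}^2$ to this sphere which equals $P_0$ outside $D$ and has $P_1$ as a regular value with exactly one preimage. Define a Hermitian matrix of trace one and a skew-Hermitian one-form by
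$$
\Pi=(1-\phi(s))P_0+\phi(s)P(\eta),\qquad a=\phi(s)[P,dP],
$$
and pull them back to $B$ by $m$. Outside $Z$ the matrix $\Pi$ is a projection and $a=[\Pi,d\Pi]$. Therefore
\begin{equation}\label{e:par}
d\Pi+[a,\Pi]=0\quad\text{outside }Z .
\end{equation}

Let $B'=B\setminus m^{-1}(Z)$. We define $V\to B$ by gluing $B^\circ\times\bb{C}^2$ to $B'\times\bb{C}^2$ via $(x,v)\mapsto(x,g(x)v)$, where
$$
g=1+(e^{2\pi i\Theta}-1)\Pi:B^\circ\cap B'\to U(2).
$$
Let $T^3$ act on $B^\circ\times\bb{C}^2$ through the first factor, and on $B'\times\bb{C}^2$ by
$$
t\cdot(x,v)=\bigl(t\cdot x,\ v+(\chi(t)-1)\Pi v\bigr).
$$
The gluing map intertwines these actions, so $V$ is an equivariant Hermitian bundle. All fixed points of $B$ lie in $B'$, and at each of them $T^3$ acts on the fibre with characters $\chi$ and $1$.

By \eqref{e:par} we have $g^{-1}(dg+[a,g])=2\pi i\,\Pi\,d\Theta$. So the formulas
$$
\nabla=d+a\ \text{ over }B',\qquad\nabla=d+a+2\pi i\,\Pi\,d\Theta\ \text{ over }B^\circ
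$$
define a unitary connection on $V$. It is invariant over the dense set $B^\circ$, and hence everywhere. Its curvature over $B^\circ$ is
\begin{equation}\label{e:curv}
F=da+a\wedge a+2\pi i\,(d\Pi+[a,\Pi])\wedge d\Theta .
\end{equation}

\subsection{The Spin Invariant}
Let $\bb{P}(V)$ be the bundle of lines in $V$, with projection $\pi$, and put $h=c_1(\cO(1))$.

\begin{prop}\label{p:spin}
The Chern classes of $V$ vanish, but $V$ has no nowhere zero section.
\end{prop}

\begin{proof}
The function $\det g=e^{2\pi i\Theta}$ extends over $B^\circ$, so $c_1(V)=0$. Let $v_0=(1,0)$ and $z=e^{-2\pi i\Theta}$. Define a $T^2$-invariant section $\psi$ by
$$
\psi=v_0\ \text{ over }B',\qquad\psi=v_0+(z-1)\Pi v_0\ \text{ over }B^\circ .
$$
At a zero of $\psi$, the Hermitian matrix $\Pi$ has the eigenvalue $1/(1-z)$, whose real part is $\frac12$. So the zeros are the points where $z=-1$ and $\Pi=\frac12\mathrm{Id}$. The second condition means $\phi=\frac12$ and $P=P_1$, which holds at exactly one point of $Q$. Thus $\Sigma=\psi^{-1}(0)$ is a single free $T^2$-orbit.

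Along $\Sigma$ we have $d\psi=\frac12dz\,v_0-2\,d\Pi\,v_0$. Here $dz$ takes every imaginary value and, independently, $d\Pi$ takes every traceless Hermitian value. So $\psi$ is transverse to zero. Since $\Sigma$ lies in $\bb{C}^3\subset B$, it is null-homologous, and $c_2(V)=0$.

Both $TB$ and $V$ have unique spin structures. The zero set of any transverse section has normal bundle $V$, and so inherits a spin structure. A transverse homotopy of sections gives a spin bordism. Hence the class of the zero set in $\Omega_2^{\rm Spin}=\bb{Z}/2$ does not depend on the section. It suffices to prove that $[\Sigma]\neq0$.

A torus action on a spin bundle over a connected base lifts to the spin structure if and only if the orbit of one frame does. At the fixed point $m^{-1}(0)$, the group $T^2$ acts trivially on the fibre of $V$, and acts on the tangent space through the simply connected group $SU(3)$. So its action lifts to the spin structures of $V$ and $TB$. The splitting $TB|_\Sigma\cong T\Sigma\oplus V|_\Sigma$ is equivariant, so the action also lifts to the spin structure of $\Sigma$. This spin structure is therefore the one given by the translation invariant framing of the torus $\Sigma$. That is the non-zero element of $\Omega_2^{\rm Spin}$ \cite[Chapter IV]{Ki}.
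\end{proof}

\begin{cor}\label{c:nomap}
We have $H^*(\bb{P}(V);\bb{Z})=H^*(B;\bb{Z})[h]/(h^2)$. The class $h$ is not the pullback of a generator of $H^2(S^2;\bb{Z})$ under any continuous map.
\end{cor}

\begin{proof}
The ring is given by the projective bundle formula. Suppose that $f:\bb{P}(V)\to S^2$ pulls back a generator to $h$. Then $(\pi,f):\bb{P}(V)\to B\times S^2$ is a cohomology isomorphism of simply connected closed manifolds, hence a homotopy equivalence. So there is a map $\sigma:B\to\bb{P}(V)$ with $\pi\sigma\simeq\mathrm{id}$ and $\sigma^*h=0$. By homotopy lifting we may take $\sigma$ to be a section. Then $\sigma^*\cO(-1)$ is a trivial line subbundle of $V$, which contradicts Proposition \ref{p:spin}.
\end{proof}

\subsection{The Coupling Form}
The connection $\nabla$ induces a connection on $\cO(1)\to\bb{P}(V)$. Let $\Omega$ be its Chern form, an invariant closed form in the class $h$. We recall its standard description as a coupling form \cite{GLS}. The vertical and horizontal spaces are $\Omega$-orthogonal, and on each fibre $\Omega$ is the Fubini--Study form of area one. At the line spanned by a unit vector $v$, its horizontal part is $-\frac{i}{2\pi}\langle Fv,v\rangle$.

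We will need several copies of $V$. Take pairwise disjoint translates $D_1,\dots,D_k\subset D$ of a smaller disc. Carry out \S\ref{ss:bundle} for each $D_i$, using the same $\phi$ and translates of one map $P$. This gives bundles $V_1,\dots,V_k$ with forms $\Omega_1,\dots,\Omega_k$. Sliding the disc inside $D$ shows that these bundles are isomorphic to one another.

\begin{prop}\label{p:form}
If $0<\mu_i\le\mu$ for all $i$, then $\om=\pi^*\om_B+\sum_i\mu_i\Omega_i$ is a $T^3$-invariant symplectic form on the fibre product $\bb{P}(V_1)\times_B\dots\times_B\bb{P}(V_k)$.
\end{prop}

\begin{proof}
Only the non-degeneracy of the horizontal part $\om_{\rm hor}$ needs checking. Consider a point over $B^\circ$, given by unit vectors $v_1,\dots,v_k$. By \eqref{e:curv},
$$
\om_{\rm hor}=\sum_{l=1}^3(dm_l+\beta)\wedge d\theta_l+\gamma,\qquad\beta=\sum_i\mu_i\langle(d\Pi_i+[a_i,\Pi_i])v_i,v_i\rangle ,
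$$
where $\Pi_i,a_i$ are the data defining $V_i$. The forms $\beta$ and $\gamma$ involve only the $dm_l$. A non-zero term of $\om_{\rm hor}^3$ must contain all three $d\theta_l$, so $\gamma$ does not contribute. Hence
$$
\om_{\rm hor}^3=(1+\beta(\partial_s))\,\om_B^3 .
$$
We have $a_i(\partial_s)=0$. Also $\partial_s\Pi_i$ is $\phi'(s)$ times a difference of two orthogonal projections, and it vanishes outside $[0,\ell]\times D_i$. So at most one term of $\beta(\partial_s)$ is non-zero, and $|\beta(\partial_s)|\le\mu\phi'<1$. Thus $\om_{\rm hor}$ is non-degenerate over $B^\circ$. Over $B^\circ\cap B'$ we have $\om_{\rm hor}^3=\om_B^3$, and by continuity this holds over all of $B'$.
\end{proof}

\section{Proof of the main results}\label{s:proof}

We treat the three parts of Theorem \ref{main} in order, and then the corollaries.

\begin{proof}[Proof of Theorem \ref{main} a)]
Let $\bb{K}$ be the Novikov field of series $\sum c_jq^{r_j}$, with $c_j\in\bb{C}$ and real exponents $r_j\to\infty$. It is algebraically closed of characteristic zero and has the cardinality of $\bb{C}$. So it is isomorphic to $\bb{C}$ as a field, and Theorem \ref{t:tel} holds over $\bb{K}$.

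For each character $\rho:H_2(M;\bb{Z})\to\bb{C}^*$, the sums
$$
\sum_A\rho(A)\,q^{\om(A)}\,\mathrm{I}^M_{g,k,A}
$$
form a cohomological field theory with flat unit on $H^*(M;\bb{K})$. By the dimension and divisor axioms it is homogeneous, for the usual grading and an Euler field whose value at the origin is $c_1(M)=2\sum x_i$. By Theorem \ref{t:gonz} its algebra is
$$
\bb{K}[x_1,\dots,x_n]/(x_i^2-\rho(A_i)q^{\la_i}),
$$
which is semisimple. The product, the pairing, the grading and $c_1$ all agree with those of $(Y^n,\om_\la)$, so the two theories coincide. The coefficient of each power of $q$ is a finite sum over $A$. Since $\rho$ is arbitrary, $\mathrm{I}^M_{g,k,A}=\mathrm{I}^{Y^n}_{g,k,A}$ for every $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} b)]
By hypothesis $\cJ$ is non-empty. Lemma \ref{l:main} below provides $J\in\cJ$ and an equivariant biholomorphism $\Phi:(M,J)\to Y^n$ with $[\Phi^*\om_\la]=[\om]$. The invariant forms $\om$ and $\Phi^*\om_\la$ both tame $J$, so the segment joining them consists of cohomologous invariant symplectic forms. The equivariant Moser argument finishes the proof.
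\end{proof}

\begin{lemma}\label{l:main}
Every non-empty open set $\mathcal U\subset\cJ$ contains a structure $J$ for which there is an equivariant biholomorphism $\Phi:(M,J)\to Y^n$ matching the classes $x_i$.
\end{lemma}

\begin{proof}
\emph{Step 1: moving the spheres $u_j$ to the minimum.}
The quantity $\sum_jH(e_j(J))$ takes finitely many values. Let $J\in\mathcal U$ minimize it. In any invariant family through $J$ we have $J_t\in\mathcal U$ for small $t$. By Lemma \ref{l:semi} and minimality, all the $e_j(J_t)$ are constant, and all the $u_j$ extend to the family. Put $\sigma_j=\partial_tu_j(\cdot,0)$. This is an invariant holomorphic section of $u_j^*T\cX$ over the whole of $\bb{P}^1$, with $dt(\sigma_j)=1$.

Given $j$ and $b\in E_j^+$, take the family and the section $\zeta$ of Lemma \ref{l:key}. Then
\begin{equation}\label{e:tau}
\tau_j:=\sigma_j-u_j^*\zeta\in\Gamma_j,\qquad R_j(\tau_j)=b .
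\end{equation}
So $R_j$ maps onto $E_j^+$, which has dimension $n-1$. Its kernel is non-zero, hence $\dim\Gamma_j\ge n$. By \eqref{e:gamma} this forces $e_j(J)=p_\es$.

We now identify $\Gamma_j$ with $E_\es^+=T_{p_\es}X$ by \eqref{e:gamma}, and put $v_j=u_j'(0)\ne0$. A dimension count gives $\ker R_j=\bb{C}v_j$.

\medskip
\emph{Step 2: making the directions $v_j$ independent.}
Among the minimizers of Step 1, choose $J$ so that $E=\mathrm{span}(v_1,\dots,v_n)$ has the largest dimension. Suppose that $\dim E<n$. Take a non-trivial relation $\sum c_iv_i=0$. Among the indices with $c_i\ne0$, let $j$ be the one for which $p_j$ comes last in our list. Since $v_j\in\ker R_j$, we have $\dim R_j(E)<n-1$. Choose $b\in E_j^+\setminus R_j(E)$, and apply Lemma \ref{l:key} to $j$ and $b$.

In a linear chart $(w,t)$ at $p_\es$, invariance gives
$$
u_i(z,t)=(zv_i(t),t),\qquad\zeta(w)=(Cw,1)
$$
for holomorphic functions $v_i(t)$ and a constant matrix $C$. Each curve $u_i(\bb{C})$ lies in $W_\es^+$, where $\zeta$ is defined. The section $\tau_i=\sigma_i-u_i^*\zeta\in\Gamma_i$ corresponds to the vector $\dot v_i-Cv_i$, where the dot denotes the derivative at $t=0$.

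If $i\ne j$ and $c_i\ne0$, then $p_i$ comes before $p_j$, so $\zeta$ is defined at $p_i$ too. Thus $\tau_i$ has no pole at infinity, and $\dot v_i-Cv_i\in\ker R_i\subset E$.

The structures $J_t$ are also minimizers. By semicontinuity and the choice of $J$, the span of the $v_i(t)$ has constant dimension for small $t$. Our relation therefore extends to a holomorphic relation $\sum c_i(t)v_i(t)=0$. Differentiating it gives $\sum c_i\dot v_i\in E$. As $\sum c_iCv_i=0$, we get $\sum c_i(\dot v_i-Cv_i)\in E$, and so $\dot v_j-Cv_j\in E$. By \eqref{e:tau} this means $b\in R_j(E)$, a contradiction. Hence $v_1,\dots,v_n$ is a basis of $T_{p_\es}X$.

\medskip
\emph{Step 3: recognizing the product.}
Let $\alpha_i,\beta_i$ be the sections from Corollary \ref{c:coh} c). The function $f_i=\beta_i/\alpha_i$ is holomorphic near $p_\es$ and satisfies $f_i(s\cdot x)=sf_i(x)$. So in a linear chart it is a non-zero linear function. For $j\ne i$, the bundle $u_j^*L_i$ has weight $0$ at both ends and is therefore equivariantly trivial. As $\beta_i$ has weight $-1$, we get $u_j^*\beta_i=0$, that is, $f_i(v_j)=0$. It follows that $f_i(v_i)\neq0$, and that $f_1,\dots,f_n$ are linearly independent.

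Now consider the section
$$
\varpi=\bigwedge_{i=1}^n(\alpha_i\,d\beta_i-\beta_i\,d\alpha_i)\ \in\ H^0\Bigl(X,\ K_X\otimes\bigotimes_iL_i^{2}\Bigr).
$$
Near $p_\es$ it equals $\prod_i\alpha_i^2\cdot df_1\wedge\dots\wedge df_n$, so it is not identically zero. The line bundle is trivial, because $c_1(X)=2\sum x_i$. Hence $\varpi$ vanishes nowhere. In particular $\alpha_i$ and $\beta_i$ have no common zero, and
$$
\Phi=([\alpha_1:\beta_1],\dots,[\alpha_n:\beta_n]):X\to Y^n
$$
is an equivariant holomorphic map with Jacobian $\varpi$. It is thus a covering of the simply connected manifold $Y^n$, hence a biholomorphism. It pulls back the $i$-th hyperplane bundle to $L_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} c)]
Apply \S\ref{s:bundle} with $(\ell_1,\ell_2,\ell_3)=(\la_{n-2},\la_{n-1},\la_n)$ and $\mu=\la_r$. Note that $r\le n-3$. For $1\le k\le r$ put
$$
M_k=\bigl(\bb{P}(V_1)\times_B\dots\times_B\bb{P}(V_k)\bigr)\times Y^{n-3-k}.
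$$
Give the first factor the form of Proposition \ref{p:form} with $\mu_i=\la_i$, and the second the product form with areas $\la_{k+1},\dots,\la_{n-3}$. The torus $T^3\times T^{n-3-k}$ acts effectively and symplectically on $M_k$. The action is Hamiltonian because $M_k$ is simply connected. For $k=1$ this torus has rank $n-1$.

Let $S^1$ act on the first factor through $t\mapsto(t,t,-t)\in T^3$, and diagonally on the second. Its action on $B$ is semi-free with eight fixed points, so it acts freely over the other points of $B$. Since $\chi(t,t,-t)=e^{2\pi it}$, it acts on the fibre over each fixed point as the diagonal rotation of $Y^{n-3}$. Hence $M_k$ is an HTW manifold.

Let $h_i$ be the class $h$ of $\bb{P}(V_i)$. The classes $h_1,\dots,h_k$, together with the $n-k$ classes pulled back from the factors $\bb{P}^1$ of $B\times Y^{n-3-k}$, form a square-zero basis of $H^2(M_k;\bb{Z})$. By Remark \ref{r:sq}, the areas of $M_k$ are $\la_1,\dots,\la_n$.

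Count the pairs $\pm x$ of primitive square-zero classes in $H^2$ that are \emph{not} pulled back from a generator of $H^2(S^2;\bb{Z})$ by any continuous map. This number is a homotopy invariant, and it is $0$ for $Y^n$. For $M_k$, the last $n-k$ basis classes are such pullbacks. On the other hand, the isomorphisms $V_i\cong V_1$ give a diagonal map $\bb{P}(V_1)\to M_k$ which pulls every $h_i$ back to $h_1$. By Corollary \ref{c:nomap}, no $h_i$ comes from $S^2$. So the number is $k$ for $M_k$, and the manifolds $Y^n,M_1,\dots,M_r$ have different homotopy types.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{range} and \ref{proj}]
The case $n=1$ of Corollary \ref{range} is elementary, and the cases $n=2,3$ are in \cite{Ka,G2,KW}. For $n\ge4$, apply parts a) and c) of Theorem \ref{main} with distinct areas and $r=n-3$.

In Corollary \ref{proj}, the fixed set is non-empty because $X$ is projective, and the condition on the weights makes the action semi-free \cite[\S2.1]{ACG}. Averaging a K\"ahler form over the circle turns $X$ into an HTW manifold whose complex structure lies in $\cJ$. Now apply Lemma \ref{l:main} to arbitrarily small neighborhoods of this structure.
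\end{proof}

\end{document}
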